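# From Diophantine lattice mismatch to Steinhaus tilings: No measurable solution in three or more dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for $d\ge3$ and every lattice in $\mathbb R^d$, no Lebesgue measurable set meets almost every congruent copy of the lattice in exactly one point. Earlier proofs need arithmetic structure, such as an integral Gram matrix. More generally, given a periodic point set and a measurable set, the rotations for which they form a tiling of a given level are nowhere dense, although there can be uncountably many. The proof rests on a quantitative ergodic theorem for rotated lattices, which we derive from a Diophantine condition on the mismatch between a lattice and its reciprocal lattice.

**Contents.** 1 Introduction · 2 Problem description · 3 Ergodic theorems · 4 Proofs of results · A Abundance of Diophantine mismatches · B Proof of the Dirichlet kernel bound

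## 1 Introduction

The unit cube is a fundamental domain of the cubic lattice, and it ceases to be one when the lattice is turned by a small angle. A more complicated set can serve both lattices. Indeed, any two lattices of equal covolume have a common measurable fundamental domain [9], even a bounded one [8]. A common measurable domain also exists for finitely many jointly incommensurate lattices of equal covolume [12]. In the 1950s, Steinhaus asked whether a single set can serve all rotations of $\mathbb Z^2$.

Jackson and Mauldin [11] constructed such a set with the axiom of choice. The *measurable Steinhaus problem* asks for a Lebesgue measurable solution, up to null sets, and it makes sense for every lattice in $\mathbb R^d$. For $\mathbb Z^2$, Croft [5] and Beck [1] excluded bounded solutions, and Kolountzakis and Wolff [14] showed that a solution must decay slowly at infinity. For $\mathbb Z^d$ with $d\ge3$, nonexistence was proved in [14], and again by Kolountzakis and Papadimitrakis [13].

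Mauldin and Yingst [15] took up general lattices. They extended the argument of [13] to further examples and showed that it cannot apply to all lattices. Chan and Mauldin [4] then proved nonexistence for every lattice in dimension $d\ge3$ that is similar to an integral lattice. Up to similarity, this is a countable family. To our knowledge, the problem for a generic lattice has remained open in every dimension $d\ge2$.

In the present work, we settle the problem for all lattices in dimension $d\ge3$. In its simplest form, our result says that no lattice $\mathcal R\subset\mathbb R^d$ and measurable set $E$ satisfy

$$\#\big(E\cap(y+R\mathcal R)\big)=1\qquad\text{for almost all }(y,R)\in\mathbb R^d\times SO(d).$$

Theorem 2.4 also allows several points per unit cell and multiple tilings, and it requires only an open set of rotations.

Our approach has parallels with the analysis of twisted bilayers by Hott, Watson and Luskin [10]. They expand a lattice average in a Fourier series, so that its error is governed by a Dirichlet kernel. They bound this kernel through a Diophantine condition on a pair of lattices, and they estimate the measure of the parameters that violate the condition. Smooth observables then converge with a rate, and rough ones converge outside an exceptional set.

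We prove analogous estimates for lattice sums averaged over rotations. The counterpart of the bilayer consists of a dilate $s\mathcal R$ and the reciprocal lattice $\mathcal R^*$. The mismatch $s$ is an integration variable, so we need no Diophantine hypothesis on $\mathcal R$ itself. The exponential sums that arise are treated with ideas from the work of Davenport [6], Bentkus and Götze [2], and Götze [7] on values of quadratic forms, see also [3].

The second ingredient is an ergodic theorem for $L^2$ observables whose exceptional set is small to a power larger than two. This extra power lets us trade regularity of $E$ against decay of $E$ at infinity, until $E$ is more regular than any set can be.

## 2 Problem description

### 2.1 Notation

Throughout, $d\ge3$, $e(t):=e^{2\pi it}$, and $\hat f(\xi):=\int f(x)e(-x\cdot\xi)\,dx$. We write $B_r(p)$ for an open ball, $dR$ for the Haar probability measure on $SO(d)$, and

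$$\varphi_N:=N^d\varphi(N\,\cdot),\qquad \Delta_yf:=f(\cdot+y)-f.$$

A *dyadic* number is an integer power of two. Constants implied by $\lesssim$ may depend on the fixed lattices, sets and cutoffs, but never on the scale parameters.

#### 2.1.1 Lattices

For $A\in GL_d(\mathbb R)$, let $\mathcal R:=A\mathbb Z^d$, with unit cell $\Gamma:=A[0,1)^d$ and reciprocal lattice $\mathcal R^*:=A^{-T}\mathbb Z^d$. A *periodic set* is a nonempty finite union of distinct cosets,

$$X=\bigcup_{\alpha\in\mathcal A}(\mathcal R+\tau_\alpha),\qquad\text{with density }\ \varrho:=\frac{\#\mathcal A}{|\Gamma|}.$$

The following notion quantifies the incommensurability of $s\mathcal R$ and $\mathcal R^*$. It is a single-scale analogue, for dilations, of the Diophantine rotations in [10].

**Definition 2.1.** Let $q,\varepsilon>0$. We call $s\in\mathbb R$ a *$(q,\varepsilon)$-Diophantine mismatch* if

$$\operatorname{dist}(sv,\mathcal R^*)>q\varepsilon\qquad\text{for all }v\in\mathcal R\text{ with }q\le|v|<2q.$$

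The set of all other $s$ is denoted by $\mathcal E(q,\varepsilon)$.

**Proposition 2.2.** *For every lattice, all $q,\varepsilon>0$ and every interval $I$,*

$$|\mathcal E(q,\varepsilon)\cap I|\le C_d\,\varepsilon\,(1+q^2|I|).$$

This is a form of the gap principle of [2, 7]. We give a short proof in Appendix A.

#### 2.1.2 Tilings

Let $E\subset\mathbb R^d$ be measurable and let $k\ge1$ be an integer. We denote by $\mathcal T_k(E,X)$ the set of $R\in SO(d)$ for which $E$ *tiles with $RX$ at level $k$*, that is,

$$\sum_{x\in X}1_E(y-Rx)=k\qquad\text{for almost every }y.\tag{2.1}$$

**Lemma 2.3.** *The set $\mathcal T_k(E,X)$ is closed. If it is nonempty, then $\varrho|E|=k$.*

*Proof.* Integrating (2.1) over $R\Gamma$ gives $\varrho|E|=k$. Given this identity, a Fourier expansion shows that (2.1) is equivalent to

$$\hat 1_E(RG)\sum_\alpha e(-G\cdot\tau_\alpha)=0\qquad\text{for all }G\in\mathcal R^*\setminus\{0\}.$$

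These conditions are closed in $R$, because $\hat1_E$ is continuous. ∎

Translating $X$, or dilating $X$ and $E$ together, does not change $\mathcal T_k(E,X)$. Hence the next assumption is no restriction.

**Assumption 1.** We have $0\in X$, and $|G|\ge1$ for all $G\in\mathcal R^*\setminus\{0\}$.

### 2.2 Results for tilings

**Theorem 2.4.** *Let $d\ge3$, let $X\subset\mathbb R^d$ be periodic, let $E\subset\mathbb R^d$ be Lebesgue measurable, and let $k\ge1$. Then $\mathcal T_k(E,X)$ is nowhere dense in $SO(d)$.*

Applying this to $-X$ and using Fubini's theorem, we obtain the answer to the measurable Steinhaus problem.

**Corollary 2.5.** *Let $d\ge3$ and $k\ge1$. For every lattice, and more generally every periodic set, $X\subset\mathbb R^d$, there is no measurable $E$ with $\#(E\cap(y+RX))=k$ for almost all $(y,R)$.*

In Theorem 2.4, "nowhere dense" cannot be replaced by "countable".

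**Proposition 2.6.** *For every lattice $\mathcal R$ there is a Borel set $E$ such that $\mathcal T_1(E,\mathcal R)$ is uncountable.*

The proofs are contained in Section 4.2.

### 2.3 Discussion of results

#### 2.3.1 Comparison with previous results

If $E$ tiles with all rotations of $\mathcal R$, then $\hat1_E$ vanishes on every sphere about the origin through a nonzero point of $\mathcal R^*$. The proof in [14] exploits the regular spacing of the squared radii when $\mathcal R=\mathbb Z^d$. The proofs in [4, 13, 15] place a second lattice on the same spheres, and thereby force a tiling at a non-integer level. Both methods use the arithmetic of the radii, and both use entire spheres. We use neither, and Theorem 2.4 appears to be new even for $\mathbb Z^3$.

For $\mathbb Z^d$ and the full rotation group, [14] also shows that every integrable tiling function is continuous. We do not extend that statement.

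#### 2.3.2 Outlook

We make no claim for $d=2$. Our kernel bound requires the typical size $N^{d/2}$ of a quadratic Weyl sum to be at most $N^{d-3/2}$, and this fails in the plane. We also do not know whether $\mathcal T_k(E,X)$ must have Haar measure zero.

### 2.4 Sketch of the proof

Suppose that $E$ tiles for an open set of rotations. Let $m(D)$ be the measure of $E$ outside $B_D(0)$, and let $\omega(N)$ be the $L^2$ modulus of continuity, at scale $1/N$, of a cutoff of $1_E$ near the origin.

A copy of $X$ through a distant point of $E$ can contain only $k-1$ further points of $E$, whereas equidistribution predicts almost $k$. Distant points of $E$ are therefore exceptional for the ergodic theorem, which yields $m(D)\lesssim\omega(D)^{2+2/d}$.

Conversely, (2.1) expresses $1_E$ through its spherical averages, and this bounds $\omega$ in terms of $m^{1/2}$. Together, the two estimates give $\omega(N)=o(N^{-1/2})$, which is impossible for a nonconstant indicator function.

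## 3 Ergodic theorems

Fix a smooth probability density $\psi$ on $SO(d)$ and define

$$\mu:=\int_{SO(d)}\psi(R)\sum_{x\in X}\delta_{Rx}\,dR.$$

This is a positive measure with

$$\mu\ge\delta_0,\qquad \sup_p\mu(B_1(p))<\infty.\tag{3.1}$$

When $p$ is large and $R$ varies, the disregistry $R^{-1}p \bmod\mathcal R$ sweeps through the unit cell many times. We thus expect $h*\mu(p)$ to be close to $\varrho\int h$.

Fix a smooth radial function $0\le\phi\le1$ that equals one for $|x|\le1$ and zero for $|x|\ge2$. Put $\eta(x):=\phi(x)-\phi(2x)$ and

$$\gamma(t):=t^{1/2}+t^{d/2}.$$

### 3.1 The averaged Dirichlet kernel

**Proposition 3.1.** *Let $\mathcal L\subset\mathbb R^d$ be any lattice, let $\tau,\beta\in\mathbb R^d$, and let $a(R,x)$ be smooth on $SO(d)\times\mathbb R^d$ and supported in $\frac12\le|x|\le2$. Define*

$$\mathcal D_N(\xi):=\int_{SO(d)}\sum_{\ell\in\mathcal L+\tau}a(R,\ell/N)\,e(\beta\cdot\ell+\xi\cdot R\ell)\,dR.$$

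*There are $n=n(d)$ and $C=C(\mathcal L)$ such that, for all $N\ge1$ and $|p|\ge2$,*

$$\|\mathcal D_N\|_{L^2(B_1(p))}\le C\,\|a\|_{C^n}\,\gamma(N/|p|).$$

The proof is given in Appendix B. It matters below that the bound holds on every unit ball and has no logarithmic loss.

### 3.2 Smooth observables

**Proposition 3.2 (Quantitative ergodic theorem).** *For every Schwartz function $\varphi$, all $N\ge1$ and all $|p|\ge2$,*

$$\Big\|\varphi_N*\mu-\varrho\int\varphi\Big\|_{L^2(B_1(p))}\lesssim\gamma(N/|p|).$$

*Proof.* By Poisson summation,

$$\varphi_N*\mu(y)=\frac1{|\Gamma|}\sum_\alpha\int\psi(R)\sum_{G\in\mathcal R^*}\hat\varphi(RG/N)\,e(y\cdot RG-\tau_\alpha\cdot G)\,dR.$$

The terms with $G=0$ sum to $\varrho\int\varphi$. For $G\neq0$, Assumption 1 gives $\sum_{N'\ge1}\eta(G/N')=1$, where $N'$ is dyadic. The piece with index $N'$ is a sum of kernels $\mathcal D_{N'}$ for the lattice $\mathcal R^*$, with amplitude

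$$a(R,x)=|\Gamma|^{-1}\psi(R)\,\eta(x)\,\hat\varphi(N'Rx/N),\qquad\|a\|_{C^n}\lesssim\min(1,N/N')^{d}.$$

Proposition 3.1 bounds the total by a constant times

$$\sum_{N'}\min(1,N/N')^d\,\gamma(N'/|p|)\lesssim\gamma(N/|p|).\qquad∎$$

### 3.3 Rough observables

Fix a ball $B:=B_{r_0}(0)$ with $r_0\ge4$, and a dyadic $D_0\ge8r_0$. For dyadic $D\ge D_0$, let

$$\mathcal S_D:=\{D\le|p|<2D\},\qquad\zeta_D:=\sum_{D/4\le D'\le8D}\eta(\cdot/D'),$$

with $D'$ dyadic. Then $\zeta_D=1$ on $D/4\le|x|\le8D$. In particular, $\mu$ may be replaced by $\zeta_D\mu$ whenever a function supported in $B$ is convolved with $\mu$ and evaluated on $\mathcal S_D$, or the other way round. For $K\ge1$, we split

$$\zeta_D\mu=\nu_D^{\rm lo}+\nu_D^{\rm hi},\qquad\nu_D^{\rm lo}:=(\check\phi)_{KD}*(\zeta_D\mu),$$

where $\check\phi$ is the inverse Fourier transform of $\phi$.

**Lemma 3.3.** *Uniformly in $D$, $K$, $p\in\mathcal S_D$ and $\xi\in\mathbb R^d$,*

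$$\|\nu^{\rm lo}_D\|_{L^2(p+B)}+(KD)^{-1}\|\nabla\nu^{\rm lo}_D\|_{L^2(p+B)}\lesssim K^{d/2},\tag{3.2}$$

$$\|\hat\nu^{\rm hi}_D\|_{L^2(B_1(\xi))}\lesssim(D/|\xi|)^{1/2}\,1_{\{|\xi|\ge KD/2\}}.\tag{3.3}$$

*Proof.* Proposition 3.2, applied to $\check\phi$ and its first derivatives with $N=KD$, gives (3.2) for $(\check\phi)_{KD}*\mu$. The support of $1-\zeta_D$ has distance at least $D/2$ from $p+B$. Moreover, $(\check\phi)_{KD}(z)$ and its gradient are $O(|z|^{-d-1})$ uniformly in $KD\ge1$. By (3.1), the function $(\check\phi)_{KD}*((1-\zeta_D)\mu)$ and its gradient are therefore $O(1)$ on $p+B$. This proves (3.2).

Next, $\hat\nu_D^{\rm hi}=(1-\phi(\cdot/KD))\,\widehat{\zeta_D\mu}$ vanishes on $B_{KD}(0)$. The function $\widehat{\zeta_D\mu}(-\xi)$ is a sum of boundedly many kernels $\mathcal D_{D'}(\xi)$ for the cosets $\mathcal R+\tau_\alpha$, with amplitude $\psi(R)\eta(x)$ and $D'\le8D$. For $|\xi|\ge D/2$ we have $\gamma(D'/|\xi|)\lesssim(D/|\xi|)^{1/2}$, so Proposition 3.1 gives (3.3). ∎

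For a function $b$ on $\mathbb R^d$, write $\|b\|_*:=\sup_\xi\|b\|_{L^2(B_1(\xi))}$.

**Lemma 3.4.** *If $h\in L^2$ is supported in $B$, then $\|b\hat h\|_2\lesssim\|b\|_*\|h\|_2$. If $b$ is bounded and $F\in L^2$, then $\|(b\hat F)^\vee\|_{L^2(B)}\lesssim\|b\|_*\|F\|_2$.*

*Proof.* Choose an even $\chi_0\in C_c^\infty$ equal to one on $B$. Then $\hat h=\hat h*\hat\chi_0$, so $|\hat h|^2\lesssim|\hat h|^2*|\hat\chi_0|$ by Cauchy–Schwarz. Integrate against $|b|^2$ and use $|b|^2*|\hat\chi_0|\lesssim\|b\|_*^2$. The second bound follows from the first by duality. ∎

**Proposition 3.5 (Ergodic theorem for rough observables).** *There is $c>0$ such that every bounded Borel function $h$ supported in $B$ with $\|h\|_2\le c$ satisfies*

$$\big|\{p:\ |p|\ge D_0,\ |h*\mu(p)|\ge\tfrac14\}\big|\lesssim\|h\|_2^{2+2/d}.$$

*Proof.* We may assume $\|h\|_2>0$. By (3.2), we have $|h*\nu^{\rm lo}_D|\le C_1K^{d/2}\|h\|_2$ on $\mathcal S_D$. Choose $K:=(8C_1\|h\|_2)^{-2/d}$, which is at least one if $c$ is small. Then $|h*\nu_D^{\rm hi}|\ge\frac18$ on the part of the set in question that lies in $\mathcal S_D$. By the Chebyshev inequality and Plancherel's theorem, the whole set has measure at most

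$$64\sum_D\|h*\nu_D^{\rm hi}\|_2^2=64\,\|b\hat h\|_2^2,\qquad b^2:=\sum_D|\hat\nu_D^{\rm hi}|^2.$$

By (3.3),

$$\|b\|_*^2\lesssim\sup_\xi\sum_{D\le2|\xi|/K}\frac D{|\xi|}\lesssim\frac1K.$$

Lemma 3.4 now bounds the measure by $CK^{-1}\|h\|_2^2\lesssim\|h\|_2^{2+2/d}$. ∎

## 4 Proofs of results

### 4.1 Regularity and decay

In this subsection, we suppose that $\mathcal T_k(E,X)$ has an interior point. After a change on a null set, $E$ is Borel. Choose $\psi$ supported in $\mathcal T_k(E,X)$ and put $f:=1_E$. Averaging (2.1) and using Lemma 2.3, we obtain

$$f*\mu=k\quad\text{almost everywhere},\qquad\varrho|E|=k.\tag{4.1}$$

Since $0<|E|<\infty$, the function $f$ is not invariant under translation by the unit vector $e_1$. We can thus fix $r_0\ge4$ so large that

$$\varrho\,|E\cap B_{r_0-2}(0)|>k-\tfrac12,\qquad c_0:=\int_{B_{r_0-3}(0)}|\Delta_{e_1}f|>0.\tag{4.2}$$

Let $B$ and $D_0$ be as in Section 3.3, and let $B':=B_{r_0-1}(0)$. Choose $\chi\in C_c^\infty(B')$ with $0\le\chi\le1$ and $\chi=1$ on $B_{r_0-2}(0)$. Define

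$$g:=\chi f,\qquad\omega(N):=\sup_{|y|\le1/N}\|\Delta_yg\|_2,\qquad m(D):=|E\setminus B_D(0)|.$$

Translations are continuous in $L^2$, so $\omega(N)\to0$. The following standard lower bound has a Fourier version that is used in [14].

**Lemma 4.1.** *For every integer $N\ge1$, we have $N\omega(N)^2\ge c_0$.*

*Proof.* Split the translation by $e_1$ in (4.2) into $N$ equal steps. All points involved lie in $B_{r_0-2}(0)$, where $g=f$ takes only the values $0$ and $1$. Each step therefore contributes at most $\|\Delta_{e_1/N}g\|_2^2$. ∎

**Lemma 4.2 (Regularity implies decay).** *For dyadic $D\ge D_0$, we have $m(D)\lesssim\omega(D)^{2+2/d}$.*

*Proof.* We have $f-g\ge0$ and $\mu\ge\delta_0$. Hence (4.1) gives, for almost every $p\in E\setminus B$,

$$g*\mu(p)=k-(f-g)*\mu(p)\le k-1.$$

Let $\varphi\in C_c^\infty(B_1(0))$ be nonnegative with integral one. By Proposition 3.2 and Cauchy–Schwarz, there is an integer $C_2$ such that

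$$\Big|g*\varphi_N*\mu(p)-\varrho\int g\Big|\le\tfrac14\qquad\text{whenever }N\ge1\text{ and }|p|\ge C_2N.$$

For large $D$, take $N:=D/C_2$ and $h:=g*\varphi_N-g$. This function is supported in $B$, and the triangle inequality gives $\|h\|_2\le\omega(N)\le C_2\,\omega(D)$. Since $\varrho\int g>k-\frac12$, we have $h*\mu\ge\frac14$ almost everywhere on $E\setminus B_D(0)$.

Proposition 3.5 proves the claim for large $D$. The finitely many remaining values are covered by enlarging the constant, because $\omega(D)>0$. ∎

**Lemma 4.3 (Decay implies regularity).** *There are constants $C_D$ such that, for dyadic $N\ge D_0$,*

$$N^{1/2}\omega(N)\lesssim N^{-1/2}+\sum_{D_0\le D<N}\min\big\{C_DN^{-1/2},\,(D\,m(D))^{1/2}\big\}+(N\,m(N))^{1/2},\tag{4.3}$$

*where the sum runs over dyadic $D$.*

*Proof.* Let $|y|\le1/N$. Since $\chi$ is smooth,

$$\|\Delta_yg\|_2\lesssim N^{-1}+\|\Delta_yf\|_{L^2(B')}.$$

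Let $f_{\rm in}$, $f_D$ and $f_{\rm out}$ be the restrictions of $f$ to $B_{D_0}(0)$, to $\mathcal S_D$ and to $\{|p|\ge N\}$. By (4.1), almost everywhere on $B$,

$$f=k-f_{\rm in}*(\mu-\delta_0)-\sum_{D_0\le D<N}f_D*\mu-f_{\rm out}*\mu.$$

*A fixed bounded piece.* On $B$, the function $f_{\rm in}*(\mu-\delta_0)$ agrees with the convolution of $f_{\rm in}$ with a finite sum of smooth densities on spheres. By stationary phase, see (B.4), the Fourier transform of this sum is $O((1+|\xi|)^{-1})$. The convolution thus lies in $H^1$ and contributes $O(N^{-1})$ to $\|\Delta_yf\|_{L^2(B')}$. Since $f_D$ vanishes on $B$, the same argument gives

$$\|\Delta_y(f_D*\mu)\|_{L^2(B')}\le C_D/N.$$

*A bound uniform in $D<N$.* We use Lemma 3.3 with $K=1$. On $B$ we have $f_D*\mu=f_D*\nu_D^{\rm lo}+f_D*\nu_D^{\rm hi}$. Minkowski's inequality and (3.2) give

$$\|\Delta_y(f_D*\nu_D^{\rm lo})\|_{L^2(B')}\le|y|\,\|f_D*\nabla\nu^{\rm lo}_D\|_{L^2(B)}\lesssim\frac DN\,m(D).$$

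By (3.3), the multiplier $b(\xi):=(e(y\cdot\xi)-1)\,\hat\nu_D^{\rm hi}(\xi)$ satisfies

$$\|b\|_*\lesssim\sup_{r>0}\ \min(1,r/N)\,(D/r)^{1/2}=(D/N)^{1/2}.$$

Using Lemma 3.4 and $m(D)\le|E|$, we conclude that

$$\|\Delta_y(f_D*\mu)\|_{L^2(B')}\lesssim(D/N)^{1/2}m(D)^{1/2}.$$

*The outer piece.* We have $0\le f_{\rm out}*\mu\le k$ by (4.1), and $\int_Bf_{\rm out}*\mu\lesssim m(N)$ by (3.1). Hence $\|f_{\rm out}*\mu\|_{L^2(B)}\lesssim m(N)^{1/2}$.

Adding these bounds and multiplying by $N^{1/2}$ gives (4.3). ∎

### 4.2 Proofs of main theorems

*Proof of Theorem 2.4.* By Lemma 2.3, it suffices to exclude an interior point, so we may work in the setting of Section 4.1. For dyadic $N\ge D_0$, put

$$\Omega_N:=N^{1/2}\omega(N),\qquad\epsilon_N:=\omega(N)^{1/d}.$$

Then $\epsilon_N\to0$, and Lemma 4.2 reads

$$(D\,m(D))^{1/2}\lesssim\epsilon_D\,\Omega_D.\tag{4.4}$$

Insert this into (4.3). For large $N$, the term $\epsilon_N\Omega_N$ is absorbed by the left-hand side. With a suitable constant $C$, we thus have for all dyadic $N\ge D_0$

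$$\Omega_N\le C+C\sum_{D_0\le D<N}\epsilon_D\,\Omega_D.$$

By induction,

$$\Omega_N\le C\prod_{D_0\le D<N}(1+C\epsilon_D).\tag{4.5}$$

All but finitely many factors are at most $2^{1/4}$. Hence $\Omega_N\lesssim N^{1/4}$, which means that $\epsilon_N\lesssim N^{-1/(4d)}$. In particular $\sum_D\epsilon_D<\infty$, and a second use of (4.5) shows that $\Omega_N$ is bounded.

Now (4.4) yields $\sum_D(D\,m(D))^{1/2}<\infty$. By dominated convergence, the right-hand side of (4.3) tends to zero. This contradicts Lemma 4.1. ∎

*Proof of Proposition 2.6.* We iterate a construction of Kolountzakis [12]. Call $(R_1,\dots,R_n)$ *incommensurate* if $\sum_jR_jG_j=0$ with $G_j\in\mathcal R^*$ forces all $G_j=0$. Each nontrivial relation holds on a null set of tuples, so almost every tuple is incommensurate. For such a tuple, Kronecker's theorem shows that $\mathbb R^d$ has dense image in $\prod_j\mathbb R^d/R_j\mathcal R$.

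Say that a compact set $F$ *packs for $R$* if it injects into $\mathbb R^d/R\mathcal R$. This is an open condition on $R$. Suppose that $F$ packs for each member of an incommensurate tuple, and let $\varepsilon>0$. We claim that some compact $F'\supset F$ with $|F'|>|\Gamma|-\varepsilon$ does so as well.

The complement $U_j$ of the image of $F$ in the $j$-th torus is open and has measure $|\Gamma|-|F|$. For small $\delta$, each $U_j$ contains the same number $n'$ of disjoint open axis-parallel cubes of side $\delta$, where $n'\delta^d>|\Gamma|-|F|-\varepsilon$. Let $\delta'<\delta$. By density, for each $i\le n'$ there is a closed cube of side $\delta'$ in $\mathbb R^d$ that projects into the $i$-th cube of every $U_j$. Adding these cubes to $F$, with $\delta'$ close to $\delta$, proves the claim.

Start with $F_0=\emptyset$ and one closed ball in $SO(d)$. Suppose that $F_n$ packs for all rotations in $2^n$ disjoint closed balls. Choose two interior points of each ball, so that all chosen points form an incommensurate tuple. The claim gives $F_{n+1}\supset F_n$ with $|F_{n+1}|>|\Gamma|-2^{-n}$. It packs on small disjoint closed balls about the chosen points, which we take inside the previous balls.

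Uncountably many $R$ belong to a ball at every stage. For each of them, $E:=\bigcup_nF_n$ injects into $\mathbb R^d/R\mathcal R$ and has measure $|\Gamma|$, so it tiles at level one. ∎

## A Abundance of Diophantine mismatches

In both appendices, $\mathcal R$ is an arbitrary lattice, and Assumption 1 is not used.

*Proof of Proposition 2.2.* It suffices to prove $|\mathcal E(q,\varepsilon)\cap I|\le C_d\,\varepsilon$ when $|I|=1/(8q^2)$. This is trivial if $\varepsilon\ge|I|$, so assume $\varepsilon<1/(8q^2)$.

Let $s,s'\in\mathcal E(q,\varepsilon)\cap I$. Choose $v,v'\in\mathcal R$ with lengths in $[q,2q)$ and $G,G'\in\mathcal R^*$ such that $|G-sv|\le q\varepsilon$ and $|G'-s'v'|\le q\varepsilon$. Then

$$G\cdot v'-G'\cdot v=(s-s')\,v\cdot v'+(G-sv)\cdot v'-(G'-s'v')\cdot v.$$

The left-hand side is an integer. The right-hand side has modulus at most $\frac12+4q^2\varepsilon<1$. Both sides therefore vanish, and

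$$|s-s'|\,|v\cdot v'|\le4q^2\varepsilon.$$

If the angle between $v$ and $v'$ is at most $\pi/3$, then $v\cdot v'\ge q^2/2$, and so $|s-s'|\le8\varepsilon$. Cover the unit sphere by $O_d(1)$ sets of angular diameter at most $\pi/3$, and sort the points $s$ by the direction of $v$. This covers $\mathcal E(q,\varepsilon)\cap I$ by $O_d(1)$ sets of diameter at most $8\varepsilon$. ∎

## B Proof of the Dirichlet kernel bound

Let $a\in C^\infty(\mathbb R^d)$ be supported in $\frac12\le|x|\le2$, with $\|a\|_{C^{2d+1}}\le1$. For $N\ge1$ and $\tau,\beta\in\mathbb R^d$, put $a_\ell:=a(\ell/N)\,e(\beta\cdot\ell)$ and

$$\vartheta(s):=\sum_{\ell\in\mathcal R+\tau}a_\ell\,e(s|\ell|^2/2),\qquad S(r):=\sum_{\ell\in\mathcal R+\tau}a_\ell\,e(r|\ell|).$$

The constants in the next three lemmas depend only on $\mathcal R$.

**Lemma B.1.** *For all $s\in\mathbb R$,*

$$|\vartheta(s)|\lesssim N^{d-3/2}+N^d\sum_{q,M}(qM)^{-3/2}\,1_{\mathcal E(q,M/N^2)}(s),\tag{B.1}$$

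*where $q$ and $M$ are dyadic, $1\lesssim q\le N$ and $M\ge1$.*

*Proof.* Consider the lattice

$$\Lambda_s:=\{(v/N,\ N(G-sv)):v\in\mathcal R,\ G\in\mathcal R^*\}\subset\mathbb R^{2d}.$$

Weyl differencing, followed by Poisson summation in $\ell$, gives

$$\begin{aligned}|\vartheta(s)|^2&\le\sum_{v\in\mathcal R,\ |v|\le4N}\Big|\sum_{\ell}a\Big(\frac{\ell+v}N\Big)\overline{a\Big(\frac\ell N\Big)}\,e(sv\cdot\ell)\Big|\\&\lesssim N^d\sum_{|v|\le4N}\ \sum_{G\in\mathcal R^*}(1+N|G-sv|)^{-2d-1}\\&\lesssim N^d\sum_{w\in\Lambda_s}(1+|w|)^{-2d-1}.\end{aligned}$$

Let $W:=\{w\in\Lambda_s:|w|<1\}$. A set of diameter less than one contains at most $\#W$ points of $\Lambda_s$, so the last sum is $O(\#W)$.

The standard symplectic form takes the integer values $v\cdot G'-v'\cdot G$ on $\Lambda_s$, so it vanishes on $W\times W$. Thus $W$ spans an isotropic subspace, which has dimension at most $d$. Let $\kappa$ be the smaller of $1$ and the length of a shortest nonzero vector of $\Lambda_s$. The points of $W$ are $\kappa$-separated, so $\#W\lesssim\kappa^{-d}$. Since $\kappa\gtrsim1/N$ and $d\ge3$,

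$$|\vartheta(s)|\lesssim N^{d/2}\kappa^{-d/2}\lesssim N^{d-3/2}\kappa^{-3/2}.$$

Let the shortest vector correspond to $(v,G)$. If $\kappa=1$ or $v=0$, then $\kappa\gtrsim1$, and the first term in (B.1) suffices.

Otherwise, choose a dyadic $q$ with $q\le|v|<2q$, so that $1\lesssim q\le N$. Let $M\ge1$ be the least dyadic number with $|G-sv|\le qM/N^2$. Then $s\in\mathcal E(q,M/N^2)$. Moreover, $\kappa\ge qM/(2N)$, as one sees from the first component of the vector if $M=1$ and from the second if $M>1$. This proves (B.1). ∎

Let $P_\delta(s):=\delta^{-1}(1+|s|/\delta)^{-2}$.

**Lemma B.2.** *If $\delta\ge1/N$ and $J$ is an interval with $|J|\ge1$, then*

$$\big\|P_\delta*|\vartheta|\big\|_{L^2(J)}\lesssim N^{d-3/2}\,|J|^{1/2}.$$

*Proof.* Let $\mathcal E=\mathcal E(q,\varepsilon)$ with $q\gtrsim1$. Proposition 2.2, applied to intervals of length $\delta$ and of length $|J|$, gives

$$\|P_\delta*1_{\mathcal E}\|_\infty\lesssim\varepsilon(N+q^2),\qquad\|P_\delta*1_{\mathcal E}\|_{L^1(J)}\lesssim\varepsilon q^2|J|.$$

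Hence $\|P_\delta*1_{\mathcal E}\|_{L^2(J)}\lesssim\varepsilon q\,(N^{1/2}+q)\,|J|^{1/2}$. With $\varepsilon=M/N^2$, the sum in (B.1) contributes at most a constant times

$$N^{d-2}|J|^{1/2}\sum_{q,M}M^{-1/2}\big(N^{1/2}q^{-1/2}+q^{1/2}\big)\lesssim N^{d-3/2}|J|^{1/2}.$$

The first term in (B.1) obeys the same bound. ∎

**Lemma B.3.** *Let $D>0$ and $T:=D/N$. Then*

$$\int_{D-1}^{D+1}|S(r)|^2\,dr\lesssim N^{2d-2}\,(T+T^{-1}).$$

*Proof.* Put $L:=\max(1,T)^{1/2}$. Fix a nonnegative $\varphi\in C_c^\infty((-\frac1{10},\frac1{10}))$ with integral one, so that $|\hat\varphi|\ge\frac12$ on $[-1,1]$. Define

$$F(z):=L\sum_\ell a_\ell\,e(D|\ell|)\,\varphi\big(L(|\ell|-z)\big).$$

This function is supported in $[N/3,3N]$, and $\int F(z)e(rz)\,dz=S(D+r)\,\hat\varphi(r/L)$. By Plancherel's theorem,

$$\int_{D-1}^{D+1}|S(r)|^2\,dr\le4\int|F(z)|^2\,dz.\tag{B.2}$$

Fix $z\in[N/3,3N]$ and introduce

$$y:=L(|\ell|-z),\qquad x:=\frac L{2z}\big(|\ell|^2-z^2\big)=y+\frac{y^2}{2zL}.$$

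Both are increasing functions of $|\ell|$. On $|y|\le\frac1{10}$ we have $\frac7{10}\le dx/dy\le\frac{13}{10}$, so there $y$ is a function of $x$ with uniformly bounded derivatives. Moreover,

$$D|\ell|=\frac Dz\cdot\frac{|\ell|^2}2+\frac{Dz}2-\frac{D}{2zL^2}\,y^2,\qquad\frac D{zL^2}\le3.$$

It follows that

$$\Phi_z(x):=\varphi(y)\,e\Big(-\frac{Dy^2}{2zL^2}\Big),$$

extended by zero, is supported in $[-1,1]$ and uniformly bounded in $C^2$. Thus $|\hat\Phi_z(\sigma)|\lesssim(1+|\sigma|)^{-2}$. Inserting the Fourier inversion formula for $\Phi_z$ into $F$, we obtain

$$|F(z)|\lesssim L\int\frac{|\vartheta((D+L\sigma)/z)|}{(1+|\sigma|)^2}\,d\sigma\lesssim L\,\big(P_{L/N}*|\vartheta|\big)(D/z).\tag{B.3}$$

Substitute $s=D/z\in[T/3,3T]$, for which $|dz|\lesssim(N/T)\,ds$. Lemma B.2, applied on $J=[0,3L^2]$, gives

$$\int|F(z)|^2\,dz\lesssim L^2\cdot\frac NT\cdot N^{2d-3}L^2=N^{2d-2}\max(T,T^{-1}).$$

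Together with (B.2), this proves the lemma. ∎

*Proof of Proposition 3.1.* We apply the preceding lemmas to the lattice $\mathcal L$, and we normalize $\|a\|_{C^n}=1$ with $n=n(d)$ large.

We use the stationary phase formula on the sphere [16, Chapter VIII]. For $b\in C^\infty(S^{d-1})$, a unit vector $u$ and $\lambda\ge\frac12$,

$$\int_{S^{d-1}}b(u')\,e(\lambda u\cdot u')\,du'=\lambda^{-\frac{d-1}2}\sum_\pm c_\pm\,b(\pm u)\,e(\pm\lambda)+O\big(\lambda^{-\frac{d+1}2}\big).\tag{B.4}$$

Here $c_\pm$ depend only on $d$, and the error is controlled by finitely many derivatives of $b$.

For $x\ne0$, the map $(R,x)\mapsto(Rx/|x|,x)$ is a proper submersion. Integration along its fibres turns $a(R,x)\,dR$ into $\Psi(u',x)\,du'$, where $\Psi$ is smooth and its derivatives are controlled by those of $a$. We apply (B.4) to each of the $O(N^d)$ terms of $\mathcal D_N$. For $r\ge1$, this yields

$$\mathcal D_N(ru)=(rN)^{-\frac{d-1}2}\sum_\pm S_{\pm,u}(\pm r)+O\big(N^{\frac{d-1}2}r^{-\frac{d+1}2}\big),$$

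where $S_{\pm,u}$ is the sum $S$ with amplitude $c_\pm|x|^{-(d-1)/2}\Psi(\pm u,x)$. Lemma B.3 applies to both signs uniformly in $u$, after complex conjugation in the case of the minus sign.

Let $D:=|p|\ge2$ and $t:=N/D$. In polar coordinates, $B_1(p)$ lies in $|r-D|\le1$ and subtends a solid angle $O(D^{1-d})$. Therefore

$$\|\mathcal D_N\|_{L^2(B_1(p))}^2\lesssim(DN)^{1-d}N^{2d-2}(t^{-1}+t)+t^{d-1}=t^{d-2}+t^{d}+t^{d-1}.$$

Since $d\ge3$, the right-hand side is $O(t+t^d)=O(\gamma(t)^2)$. ∎

## List of symbols

| Symbol | Meaning |
|---|---|
| $\mathcal R$, $\mathcal R^*$, $\Gamma$ | Lattice, reciprocal lattice and unit cell, Section 2.1.1 |
| $X$, $\varrho$ | Periodic set and its density, Section 2.1.1 |
| $\mathcal E(q,\varepsilon)$ | Non-Diophantine mismatches, Definition 2.1 |
| $\mathcal T_k(E,X)$ | Rotations that give a tiling of level $k$, (2.1) |
| $\mu$ | Counting measure of $X$ averaged over rotations, Section 3 |
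| $\mathcal D_N$ | Averaged Dirichlet kernel, Proposition 3.1 |
| $\omega(N)$, $m(D)$ | Local modulus of continuity and tail measure of $E$, Section 4.1 |
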